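\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{A Structure Theorem for\\ Incomplete Information Robustness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An analyst knows only that the true game is close to her model. A set of
outcomes is robust if every nearby common prior game has a Bayes Nash
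equilibrium close to the set. This paper shows that every game with finitely
many actions and no duplicate actions has a smallest closed robust set. That
set consists exactly of the limits of equilibrium outcomes of nearby games
that have a \emph{unique} equilibrium. It is convex and contains an
equilibrium of the model. In particular, every such game has an equilibrium
that is uniquely selected by arbitrarily small ex ante perturbations. Neither
supermodularity nor a potential is assumed, and the model may have complete
or incomplete information. The conclusion fails if nearby games are solved by
belief-invariant Bayes correlated equilibrium.
\end{abstract}

\section{Introduction}\label{sec:intro}

An analyst who writes down a game cannot be sure that she has described the
players' information correctly. On an event of small probability, payoffs and
beliefs may differ from those in her model. Two literatures start from this
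observation. One constructs particular nearby games that have a unique
equilibrium, and uses them to select among the equilibria of the model
\citep{rubinstein,cvd}. The other looks for predictions that agree with some
equilibrium of every nearby game, and calls them robust
\citep{km,mu05,mu26}.

Which predictions are robust? A robust prediction cannot exclude an outcome
that nearby games select uniquely. This paper proves that there is no other
restriction: the uniquely selected outcomes, taken together, are themselves a
robust prediction. The two literatures therefore describe the same set.

\subsection*{Motivating example}

The following game is studied by \citet{liu} and \citet{mu26}. Two players
choose $a_1,a_2\in\{-1,1\}$. A state $\omega\in\{-1,1\}$ is uniformly
distributed, and neither player has information about it. Both receive
$(1+\omega a_1a_2)/2$. Every action profile yields an expected payoff of
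$1/2$, so every strategy profile is a Bayes Nash equilibrium (BNE).

Five outcomes are selected by nearby games. First, fix one of the four action
profiles $a^*$. Suppose that with small probability, and without knowing it,
player $i$ is in state $\omega=1$ and faces an opponent who is committed to
the action $a_i^*$. Then $a_i^*$ is strictly dominant for player $i$. Second,
\citet{mu26} construct an email game whose unique BNE converges to the
uniform distribution $\mu^e$ on $\{(a,\omega)\mid \omega a_1a_2=1\}$. A public
lottery over these five nearby games selects any mixture of the five
outcomes. Hence every closed robust set contains their convex hull.

The convex hull is also robust. Any limit of equilibrium outcomes of nearby
games is a belief-invariant Bayes correlated equilibrium (BIBCE) of the model.
Here belief invariance says that each $a_i$ is independent of $\omega$, so
that
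\[
\mu(a,\omega)=\tfrac18\,(1+c_1a_1+c_2a_2+c_3a_1a_2+\lambda\,\omega a_1a_2),
\]
and obedience says that $\lambda\ge0$. The difference $\mu-\lambda\mu^e$ does
not depend on $\omega$, and it is nonnegative because it equals $\mu$ where
$\omega a_1a_2=-1$. Thus $\mu$ is a mixture of the five outcomes.

In this example, then, there is a smallest closed robust set, and it is the
whole set of BIBCE. At the other extreme, in a $2\times2$ coordination game
with a strictly risk-dominant equilibrium, that equilibrium alone is robust
\citep{km}, and an email game selects it. In both cases the smallest robust
set can be identified because nearby games with a unique equilibrium are easy
to construct. To my knowledge, it was not known whether a general game has
such nearby games arbitrarily close to it.

\subsection*{Main contribution}

Call an outcome \emph{selectable} if it is a limit of equilibrium outcomes of
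finite games that converge to the model, each of which has exactly one BNE, a
strict one. Assume only that no player has two actions that always give him
the same payoff. Theorem~\ref{thm:main} states that
\begin{quote}
\emph{a closed set of outcomes is robust if and only if it contains every
selectable outcome.}
\end{quote}
The selectable outcomes form a nonempty compact convex set of BIBCE, and at
least one of them is a BNE of the model.

A robust equilibrium need not exist \citep{km}, but the theorem shows that
robustness always delivers one sharpest set-valued prediction. It follows
that closed robust sets obtained from different sufficient conditions can be
intersected. It also follows that the email game method of refuting
robustness is complete: whenever a closed set is not robust, nearby games
with a unique equilibrium show that it is not.

The main step is Theorem~\ref{thm:selection}: every finite nearby game has an
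equilibrium that a further, arbitrarily small, perturbation selects uniquely.
The obstacle is that small changes in incentives cannot remove a strict
equilibrium. To get around it, we replicate the game around a long ring and
let the players observe their position with noise, as in a global game. The
types on a short arc are given arbitrary payoffs. The approximate equilibria
of the remaining types fall into connected components, each of which has a
topological degree. If two components had nonzero degree, they could be
joined in an equilibrium of a ring twice as long, and rotating that
equilibrium would trace a path from one component to the other. Hence only
one component has nonzero degree. Hopf's extension theorem then cancels all
equilibria but one, using changes in incentives that are small off the arc.
Types of small total probability supply these changes.

\subsection*{Related literature}

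Robustness was introduced by \citet{km} for complete information games and
extended to sets by \citet{mu05}. \citet{mu26} extend it to incomplete
information games, and I use their definition of a nearby game. They solve
nearby games by BIBCE, building on \citet{pram}, whereas I keep the BNE of
\citet{km}. Section~\ref{sec:bibce} shows that this choice matters.
\citet{km}, \citet{ui}, and \citet{mu05,mu26} give sufficient conditions for
their notions of robustness. \citet{ot} prove a converse in generic
binary-action supermodular games, and \citet{mot} develop the construction
behind it for information design. The present results need no restriction of
this kind, and they are new also when the model has complete information.

Uniqueness under small perturbations is established by \citet{cvd} for
$2\times2$ games and by \citet{fmp} for supermodular games. For general games,
the closest result is the structure theorem of \citet{wy}: under a richness
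assumption, every rationalizable action of a type is uniquely rationalizable
for some nearby type. Their notion of closeness is interim, so the nearby
type may be very unlikely in the game that contains it.
Theorem~\ref{thm:main} is an ex ante counterpart, in which the smallest robust
set takes the place of the rationalizable actions.

\citet{takahashi} and \citet{hu} show by example that perturbed types who
react to other players can overturn predictions that committed types cannot.
The example of \citet{hu} has a unique BNE and uses types who are paid for
predicting an opponent's action. The auxiliary types below are a general
version of this device.

Several tools are borrowed. Removing fixed points of index zero goes back to
\citet{oneill}. \citet{gw} bring this idea to games, and \citet{glp} use
Hopf's theorem to make an equilibrium of index $+1$ unique by adding
strategies. Here the action sets are fixed, and a strict equilibrium, which
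has index $+1$, need not be selectable. Smoothing best responses by private
shocks is due to \citet{harsanyi}. Players serve as gates of a circuit in
\citet{dgp}, and Lemma~\ref{lem:circuit} adapts the approximation of
continuous functions by threshold units \citep{cybenko}. The counting modulo
$p$ in Lemma~\ref{lem:principal} is classical \citep{kz}. The new ingredient
is the ring argument of Section~\ref{sec:ring}.

\section{Model}\label{sec:model}

\subsection{Incomplete information games}

The set of players is $I=\{1,\dots,n\}$ with $n\ge2$. Player $i$ has a finite
set $A_i$ of at least two actions, and $A=\prod_iA_i$. We identify a payoff
state of player $i$ with his payoff function $\theta_i:A\to\R$, and write
$\theta=(\theta_i)_{i\in I}$. Throughout, $|\cdot|$ is the maximum norm and
$d$ is the total variation distance.

A \emph{game} is a pair $U=(S,P)$. Here $S=\prod_iS_i$ is a countable set of
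type profiles, and $P$ is a probability distribution of $(s,\theta)$ with
countable support. Every type has positive probability, and the payoff
functions in the support are uniformly bounded. The game is \emph{finite} if
the support of $P$ is finite.

A strategy profile $\sigma$ assigns a mixed action to each type. The
\emph{payoff vector} of type $s_i$ is
\[
V_{s_i}(\sigma)=\sum_{s_{-i},\theta}P(s_{-i},\theta\mid s_i)
\sum_{a_{-i}}\Big(\prod_{j\ne i}\sigma_j(a_j\mid s_j)\Big)\,
\theta_i(\cdot,a_{-i})\in\R^{A_i}.
\]
The profile is a BNE if every type uses only actions that maximize its payoff
vector. A BNE is \emph{strict} if every type has only one such action. Every
game has a BNE \citep{mw}.

\subsection{The analyst's model and its outcomes}

The analyst's model is a game $G=(T,\pi)$, which need not be finite. Let
$\Theta_i$ be the set of payoff functions of player $i$ that have positive
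probability under $\pi$, and let $\Theta=\prod_i\Theta_i$. The model has
\emph{no duplicate actions} if, for every $i$ and all $a_i\ne a_i'$, there are
$\theta_i\in\Theta_i$ and $a_{-i}$ with
$\theta_i(a_i,a_{-i})\ne\theta_i(a_i',a_{-i})$.

Let $\calO$ be the set of distributions on $A\times T\times\Theta$ whose
marginal on $T\times\Theta$ is $\pi$. These are the \emph{outcomes} of the
model. An outcome $\mu$ is a BIBCE if it is obedient and belief-invariant,
that is, if
\begin{gather*}
\sum_{a_{-i},t_{-i},\theta}\mu(a,t,\theta)
\big(\theta_i(a)-\theta_i(a_i',a_{-i})\big)\ge0
\quad\text{for all }i,t_i,a_i,a_i',\\
\mu(a_i,t,\theta)=\mu(a_i,t_i)\,\pi(t_{-i},\theta\mid t_i)
\quad\text{for all }i,a_i,t,\theta.
\end{gather*}

\subsection{Elaborations}

A type $s_i$ of a game $(S,P)$ is \emph{standard} if
$P(\theta_i\in\Theta_i\mid s_i)=1$.

\begin{definition}\label{def:elab}
A game $(S,P)$ with labels $\tau_i:S_i\to T_i$ is an
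\emph{$\varepsilon$-elaboration} of $G$ if the following hold.
\begin{enumerate}
\item[(E1)] With probability at least $1-\varepsilon$, all players have
standard types.
\item[(E2)] The distribution of $(\tau(s),\theta)$ is within distance
$\varepsilon$ of $\pi$.
\item[(E3)] For each $i$, with probability at least $1-\varepsilon$, the
distribution of $(\tau_{-i}(s_{-i}),\theta)$ given $s_i$ is within distance
$\varepsilon$ of $\pi(\cdot\mid\tau_i(s_i))$.
\end{enumerate}
\end{definition}

This is Definition~3 of \citet{mu26} in the present
notation.\footnote{They require the labels to be onto but allow types of
probability zero, so that requirement has no effect.} The model is a
$0$-elaboration of itself. The \emph{outcome} of a strategy profile of an
elaboration is the distribution of $(a,\tau(s),\theta)$ that it induces.

\section{Robustness}\label{sec:robust}

\begin{definition}\label{def:robust}
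A set $\calE\subseteq\calO$ is \emph{robust} if, for every $\delta>0$, there
is $\varepsilon>0$ such that every $\varepsilon$-elaboration has a BNE whose
outcome is within distance $\delta$ of some element of $\calE$.
\end{definition}

\begin{definition}\label{def:select}
An outcome $\mu\in\calO$ is \emph{selectable} if, for every $\varepsilon>0$,
some finite $\varepsilon$-elaboration has exactly one BNE, this BNE is strict,
and its outcome is within distance $\varepsilon$ of $\mu$. The set of
selectable outcomes is denoted by $\calM$.
\end{definition}

\begin{remark}
If $T$ and $\Theta$ are singletons, (E1) is the definition of \citet{km}. It
then implies (E2), and by Markov's inequality it implies (E3) with
$\sqrt\varepsilon$ in place of $\varepsilon$ \citep[Section~7.1]{mu26}. So in
a complete information game, Definition~\ref{def:robust} is robustness to all
elaborations in the sense of \citet{km} and \citet{mu05}.
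\end{remark}

\begin{remark}
Every BNE is a BIBCE. A robust set of BIBCE is therefore also robust in the
sense of \citet{mu26}.
\end{remark}

We need two routine facts, which are proved in Appendix~\ref{app:robust}. The
first is essentially contained in \citet{mu26}.

\begin{lemma}\label{lem:limit}
The set $\calO$ is compact. If $\mu^k$ is a BNE outcome of an
$\varepsilon_k$-elaboration and $\varepsilon_k\to0$, then $(\mu^k)$ has a
subsequence converging to an element of $\calO$, and every such limit is a
BIBCE.
\end{lemma}

\begin{lemma}\label{lem:finite}
The set of BNE outcomes of $G$ is closed. For every $\varepsilon$-elaboration
$U$ and every $\gamma>0$, there is a finite $(\varepsilon+\gamma)$-elaboration
each of whose BNE outcomes is within distance $\gamma$ of a BNE outcome
of~$U$.
\end{lemma}

\section{Rings}\label{sec:ring}

This section develops the tool on which the main results rest. Assume that $G$
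has no duplicate actions. Fix a finite $\varepsilon$-elaboration $U=(S,P)$ and
a number $\eta\in(0,1)$. The letter $r$ denotes a type of any player in $U$,
and $i$ denotes the player to whom $r$ belongs. Let $\Sigma$ be the set of
strategy profiles of $U$.

\subsection{Nudges and shocks}

We describe two ways of changing the payoff vector of a type slightly. Both
use only payoff functions that a standard type may have.

For each player, choose a finite set $\Theta_i^0\subseteq\Theta_i$ that
already distinguishes any two of his actions. Let $\Theta_r$ consist of
$\Theta_i^0$ and the payoff functions that type $r$ has with positive
probability. If $r$ is standard, then $\Theta_r\subseteq\Theta_i$. Let $C$
bound the absolute values of the functions in all the sets $\Theta_r$. It
does not depend on $\eta$.

A \emph{switch} of $r$ is a triple $e=(\theta_i,a_{-i},a_{-i}')$ in which
$\theta_i\in\Theta_r$ and the two profiles differ in the action of exactly one
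player, denoted by $j(e)$. Let $E_r$ be the set of switches, and put
\[
u_e=\theta_i(\cdot,a_{-i})-\theta_i(\cdot,a_{-i}'),\qquad
o_e=\tfrac12\big(\theta_i(\cdot,a_{-i})+\theta_i(\cdot,a_{-i}')\big).
\]
Let $L_r\subseteq\R^{A_i}$ be the span of the vectors $u_e$. The \emph{nudge}
produced by $q\in[0,1]^{E_r}$ is
\[
h_r(q)=\frac{\eta}{|E_r|}\sum_{e\in E_r}\big(q_e-\tfrac12\big)u_e.
\]
This affine map sends the center of the cube to $0$, and its linear part is
onto $L_r$. We can therefore fix $\alpha>0$ and, for every $r$, an affine map
\begin{equation}\label{eq:Q}
Q_r:\{h\in L_r\mid |h|\le3\alpha\}\to[0,1]^{E_r}
\quad\text{with}\quad h_r(Q_r(h))=h.
\end{equation}

Let $D_r$ be the convex hull of $V_r(\Sigma)$, which is compact. For
$\theta_i\in\Theta_r$, any two vectors $\theta_i(\cdot,a_{-i})$ differ by an
element of $L_r$, as we see by changing one action at a time. Hence $D_r$ lies
in a translate $Y_r$ of $L_r$. Write $D=\prod_rD_r$, $Y=\prod_rY_r$, and
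$V=(V_r)_r:\Sigma\to D$.

Next, let $\nu_r$ be the uniform distribution on
$\Lambda_r=\{\rho\in\R_+^{\Theta_r\times A_{-i}}\mid\sum\rho\le1\}$. The
\emph{shock} produced by $\rho\in\Lambda_r$ is
\[
\zeta_r(\rho)=\frac{\eta}{|E_r|}\sum_{e\in E_r}o_e
+\eta\sum_{\theta_i,a_{-i}}\rho(\theta_i,a_{-i})\,\theta_i(\cdot,a_{-i}),
\]
so that $|\zeta_r(\rho)|\le2C\eta$. As there are no duplicate actions, the
difference between any two coordinates of $\zeta_r$ is a nonconstant affine
function of $\rho$. Thus, for every $y_r\in\R^{A_i}$, the vector
$y_r+\zeta_r(\rho)$ has a unique best action for $\nu_r$-almost every $\rho$.
Let $b_r(y_r)\in\Delta(A_i)$ be the distribution of this action. By dominated
convergence, $b=(b_r)_r:Y\to\Sigma$ is continuous.

\subsection{The ring}

Suppose that nature draws a location $z$ uniformly on a ring, independently of
$(s,\theta)$. Besides his type in $U$, each player observes a \emph{site}.
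Given $z$, the sites are independent and uniform on $\{z,\dots,z+H-1\}$. If
the types at site $m$ follow $x_m\in\Sigma$, then the payoff vectors at site
$\ell$ are
\begin{equation}\label{eq:v}
v_\ell(x)=\frac1H\sum_{z=\ell-H+1}^{\ell}
V\Big(\frac1H\sum_{m=z}^{z+H-1}x_m\Big)\in D.
\end{equation}
We use this formula for all sequences $x\in\Sigma^{\Z}$, and treat a ring as a
periodic sequence. Define $\Phi:Y^{\Z}\to D^{\Z}$ by
\[
\Phi_\ell(y)=v_\ell\big((b(y_m))_{m\in\Z}\big).
\]
The map $\Phi$ commutes with shifts, and $\Phi_\ell(y)$ depends only on the
$y_m$ with $|m-\ell|<H$. A fixed point of $\Phi$ is called a \emph{solution}.

Let $c$ be the diameter of $D$. Fix $H$ so large that $c/H<\alpha/2$ and, for
all $y,y'\in D^{\Z}$,
\begin{equation}\label{eq:H}
\sup_\ell|y_\ell-y_\ell'|\le c/H\quad\Longrightarrow\quad
\sup_\ell|\Phi_\ell(y)-\Phi_\ell(y')|\le\alpha/2.
\end{equation}
This is possible because $b$ is uniformly continuous on $D$, $V$ is uniformly
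continuous, and averaging does not increase distances, whatever the value of
$H$.

Then fix a prime $p\ge2H/\eta$. Identify $Y^p$ with the $p$-periodic
sequences, with sites $0,\dots,p-1$, so that $\Phi$ restricts to a map
$Y^p\to D^p$. The sites in $W=\{H,\dots,p-1-H\}$ are \emph{interior}. The
other sites form an arc that covers at most a fraction $\eta$ of the ring.
Let $O$ be a bounded open neighborhood of $D$ in $Y$, and define
\[
\Omega=\{y\in O^p\mid |y_\ell-\Phi_\ell(y)|<\alpha\text{ for all }\ell\in W\}.
\]
This is a bounded open subset of $Y^p$. At its points, the equilibrium
conditions hold approximately at interior sites and are ignored on the arc.
The \emph{windows} of a sequence $y\in Y^{\Z}$ are the vectors
$(y_m,\dots,y_{m+p-1})\in Y^p$, for $m\in\Z$.

\begin{lemma}\label{lem:slide}
All windows of a solution lie in the same connected component of $\Omega$.
\end{lemma}

\begin{proof}
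Let $y$ be a solution. The outer sums in \eqref{eq:v} for $\ell$ and $\ell+1$
share all but one term, so $|y_{\ell+1}-y_\ell|\le c/H$. For
$\lambda\in[0,1]$, put
$y^\lambda_\ell=(1-\lambda)y_\ell+\lambda y_{\ell+1}\in D$. By \eqref{eq:H},
\[
|y^\lambda_\ell-\Phi_\ell(y^\lambda)|
\le|y^\lambda_\ell-y_\ell|+|\Phi_\ell(y)-\Phi_\ell(y^\lambda)|<\alpha
\quad\text{for all }\ell\in\Z.
\]
At an interior site of a window, $\Phi$ depends only on coordinates in that
window. Hence every window of $y^\lambda$ is in $\Omega$. As $\lambda$ runs
from $0$ to $1$, we obtain a path in $\Omega$ from each window of $y$ to the
next.
\end{proof}

\subsection{The principal component}

Our goal is Lemma~\ref{lem:deform} below. It holds trivially if $Y$ is a
single point, so in this subsection we assume that $\dim Y\ge1$. Then $Y^p$ is
a Euclidean space of dimension at least two.

All fixed points of $\Phi$ in $Y^p$ lie in $\Omega$. They form a compact set,
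so they meet only finitely many components. The boundary of a component $K$ is
disjoint from $\Omega$, so the Brouwer degree $\deg K=\deg(\id-\Phi,K,0)$ is
defined. Since $\Phi$ takes values in the compact convex set $D^p$, these
degrees sum to one.

\begin{lemma}\label{lem:principal}
Exactly one component $K^*$ of $\Omega$ has nonzero degree. It has degree one
and contains a constant solution $y^*=(y^\circ,\dots,y^\circ)$.
\end{lemma}

\begin{proof}
Let $K$ and $K'$ be components of nonzero degree. Consider two maps on
$Y^p\times Y^p$. The first is $\Phi\times\Phi$, which describes two separate
rings. The second is the restriction $\Phi^{(2)}$ of $\Phi$ to $2p$-periodic
sequences, which describes one ring of twice the length. They agree at the
sites in $W$ and $p+W$, and both take values in $D^{2p}$. Every fixed point of
a convex combination of them therefore lies in $\Omega\times\Omega$, and so
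not on the boundary of $K\times K'$. By homotopy invariance and the product
formula,
\[
\deg(\id-\Phi^{(2)},K\times K',0)=\deg K\cdot\deg K'\ne0.
\]
So some solution has one window in $K$ and another in $K'$, and $K=K'$ by
Lemma~\ref{lem:slide}. As the degrees sum to one, exactly one component $K^*$
has nonzero degree, and $\deg K^*=1$.

Let $J$ rotate the sites of the ring by one step, and let $Z$ be the set of
fixed points of $\Phi$ in $K^*$. Both $Z$ and the set of remaining fixed
points are compact, and $JZ=Z$ by Lemma~\ref{lem:slide}. Suppose that $Z$
contains no constant sequence. Then $Z$ has a bounded open $J$-invariant
neighborhood $B$ whose closure contains no other fixed point and no constant
sequence. By excision, $\deg(\id-\Phi,B,0)=1$. Since $p$ is prime, every point
of $\bar B$ has $p$ distinct rotations.

We approximate $\id-\Phi$ uniformly on $\bar B$ by a smooth map that commutes
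with $J$ and has $0$ as a regular value. First take a smooth approximation and
average it over the rotations, so that it commutes with $J$. Next, given
$y\in\bar B$ and a vector $\xi$, take a smooth real function $\chi$ that
equals one at $y$ and zero at the other rotations of $y$. The map
$y'\mapsto\sum_{m=0}^{p-1}\chi(J^{-m}y')J^m\xi$ commutes with $J$ and equals
$\xi$ at $y$. By compactness, finitely many such maps span all directions at
every point of $\bar B$. By the parametric form of Sard's theorem, adding
almost any linear combination of them makes $0$ a regular value.

The zeros of the resulting map form orbits of size $p$, and its Jacobian
determinant is constant on each orbit. Its degree on $B$ is thus divisible by
$p$. If the approximation is close enough, this degree is one, which is a
contradiction.
\end{proof}

We now use Hopf's extension theorem in the following form. \emph{Let
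$B\subset\R^N$ be bounded, open, and connected, with $N\ge2$. If a continuous
map $\bar B\to\R^N$ has no zero on $\partial B$ and has degree zero, then it
agrees on $\partial B$ with a continuous map
$\bar B\to\R^N\setminus\{0\}$.}\footnote{See \citet[Chapter~5,
Section~1]{hirsch}. The theorem there concerns compact connected manifolds with
boundary. Apply it to such an $N$-dimensional submanifold of $B$ that has all
the zeros in its interior.}

\begin{lemma}\label{lem:deform}
There are a point $y^\circ\in D$ with $y^\circ=V(b(y^\circ))$ and a continuous
map $\Psi:Y^p\to Y^p$ with the following properties.
\begin{enumerate}
\item[(i)] The only fixed point of $\Psi$ is $y^*=(y^\circ,\dots,y^\circ)$,
and $\Psi$ is constant near $y^*$.
\item[(ii)] The difference $\Psi-\Phi$ is bounded, and
$|\Psi_\ell-\Phi_\ell|\le2\alpha$ for all $\ell\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $y^*$ from Lemma~\ref{lem:principal}. Then $y^\circ=V(b(y^\circ))$ by
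\eqref{eq:v}. We modify $\id-\Phi$ inside the finitely many components that
contain its zeros, keeping its boundary values. In a component $K\ne K^*$,
Hopf's theorem removes all zeros. In $K^*$, choose a closed ball
$\bar B\subset K^*$ centered at $y^*$. Define the map to be $y-y^*$ on
$\bar B$, and extend it continuously to the rest of $K^*$. The set
$K^*\setminus\bar B$ is connected, and the degree on it is $1-1=0$. So Hopf's
theorem removes all zeros there as well.

We obtain a continuous map $\psi$ that vanishes only at $y^*$, equals $y-y^*$
near $y^*$, and equals $\id-\Phi$ outside $\Omega$. On $\Omega$, divide $\psi$
by $\max\{1,\max_{\ell\in W}|\psi_\ell|/\alpha\}$. This factor is one on
$\partial\Omega$ and near $y^*$, so all the stated properties are preserved.
Now $|\psi_\ell|\le\alpha$ on $\Omega$ for $\ell\in W$.

Put $\Psi=\id-\psi$. Then (i) holds. The difference
$\Psi-\Phi=(\id-\Phi)-\psi$ is continuous and vanishes outside the bounded set
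$\Omega$. On $\Omega$, each of its two terms has norm at most $\alpha$ at
interior sites. This gives (ii).
\end{proof}

\section{Main results}\label{sec:main}

\subsection{The smallest robust set}

\begin{theorem}\label{thm:main}
Suppose that $G$ has no duplicate actions. Then a closed set
$\calE\subseteq\calO$ is robust if and only if $\calM\subseteq\calE$. The set
$\calM$ is a nonempty compact convex set of BIBCE, and it contains the outcome
of a BNE of $G$.
\end{theorem}

A set is robust exactly when its closure is, so the theorem describes all
robust sets. The following corollaries are stated under the same assumption.
The first is immediate.

\begin{corollary}
The intersection of any family of closed robust sets is robust. A single
outcome is robust if and only if it is the only selectable outcome.
\end{corollary}

The second concerns a designer who can perturb the model slightly and who
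expects the equilibrium that is worst for her. She loses nothing by using only
finite games with a unique equilibrium.

\begin{corollary}
Let $\varphi$ be a bounded function of $(a,t,\theta)$. Then
\[
\lim_{\varepsilon\downarrow0}\ \sup_{U}\ \inf_{\mu}\ \mathrm E_\mu[\varphi]
=\max_{\mu\in\calM}\mathrm E_\mu[\varphi],
\]
where on the left $U$ ranges over $\varepsilon$-elaborations and $\mu$ over
the BNE outcomes of $U$. The limit is the same if $U$ ranges only over finite
$\varepsilon$-elaborations with a unique BNE.
\end{corollary}

Indeed, for either range of $U$, robustness of $\calM$ gives the inequality
``$\le$'' and Definition~\ref{def:select} gives ``$\ge$''.

In the motivating example, every closed robust set contains all BIBCE, so
$\calM$ is the set of all BIBCE. By contrast, \citet{mu26} show that $\mu^e$
alone is robust when nearby games are solved by BIBCE.

\subsection{Proof of Theorem~\ref{thm:main}}

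Theorem~\ref{thm:main} is derived from the following selection theorem.

\begin{theorem}\label{thm:selection}
Suppose that $G$ has no duplicate actions. Every finite
$\varepsilon$-elaboration $U$ has a BNE $\sigma$ with the following property.
For every $\gamma>0$, some finite $(\varepsilon+\gamma)$-elaboration has
exactly one BNE, this BNE is strict, and its outcome is within distance
$\gamma$ of the outcome of $\sigma$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It follows from Definition~\ref{def:select} that $\calM$ is closed. By
Lemma~\ref{lem:limit}, it is compact and consists of BIBCE. A publicly
observed lottery over two $\varepsilon$-elaborations is an
$\varepsilon$-elaboration. If each of the two has exactly one BNE, a strict
one, then so does the lottery. Hence $\calM$ is convex.

Let $\calE$ be closed and robust, and let $\mu\in\calM$. Applying
Definition~\ref{def:robust} to the elaborations that select $\mu$ shows that
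$\mu$ is arbitrarily close to $\calE$. Thus $\calM\subseteq\calE$.

Now let $U^k$ be any sequence of $\varepsilon_k$-elaborations with
$\varepsilon_k\to0$. Apply Lemma~\ref{lem:finite} and then
Theorem~\ref{thm:selection}, both with $\gamma=1/k$. This gives a finite
$(\varepsilon_k+2/k)$-elaboration with exactly one BNE, a strict one, whose
outcome $\hat\mu^k$ is within distance $2/k$ of a BNE outcome $\mu^k$ of
$U^k$. By Lemma~\ref{lem:limit}, a subsequence of $(\hat\mu^k)$ converges to
an element of $\calO$. This limit is selectable by definition. Hence a
subsequence of $(\mu^k)$ converges to an element of $\calM$.

Taking $U^k=G$ and using the first statement of Lemma~\ref{lem:finite}, we see
that $\calM$ contains a BNE outcome of $G$. If $\calM$ were not robust, we
could choose the $U^k$ so that all their BNE outcomes stay a fixed distance
away from $\calM$, contrary to the previous paragraph. So $\calM$ is robust,
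and so is every set that contains it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:selection}}

It remains to turn the map $\Psi$ into a game.

\begin{lemma}\label{lem:realize}
Let $U$, $\eta$, and $y^\circ$ be as in Section~\ref{sec:ring}. Some finite
$(\varepsilon+4n\eta)$-elaboration has exactly one BNE, this BNE is strict,
and its outcome is within distance $4n\eta$ of the outcome of the strategy
profile $b(y^\circ)$ in $U$.
\end{lemma}

The proof is in Appendix~\ref{app:main}. It adds to the ring a finite circuit
of very unlikely types, which respond to the average behavior of all the other
types and compute $\Psi-\Phi$. At interior sites, this correction is small
enough to be delivered by nudges, so standard types remain standard. On the
arc it may be large, and there we change the payoff functions.

\begin{proof}[Proof of Theorem~\ref{thm:selection}]
For each $\eta$, let $\sigma^\eta=b(y^\circ)$. We have
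$V(\sigma^\eta)=y^\circ$, and shocks have norm at most $2C\eta$. So every
action used in $\sigma^\eta$ is within $4C\eta$ of a best response to
$\sigma^\eta$. Along some sequence $\eta\to0$, the profiles $\sigma^\eta$
therefore converge to a BNE $\sigma$ of $U$. Given $\gamma$, apply
Lemma~\ref{lem:realize} with a sufficiently small $\eta$ from this sequence.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Correlated play in nearby games}\label{sec:bibce}

\citet{mu26} replace BNE by BIBCE in Definition~\ref{def:robust}. A BIBCE of
an elaboration draws a profile of recommended actions given $(s,\theta)$, in
such a way that the distribution of player $i$'s recommendation depends only
on $s_i$ and obeying is optimal. Theorem~\ref{thm:main} does not extend to
this notion.

\begin{proposition}\label{prop:parity}
Let $G$ be the complete information game with four players, actions
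$a_i\in\{-1,1\}$, and common payoff $a_1a_2a_3a_4$. Let $\mu$ be any
distribution on $\{a\mid a_1a_2a_3a_4=1\}$ under which each $a_i$ is uniform.
Then every $\varepsilon$-elaboration has a BIBCE whose outcome is within
distance $17\varepsilon$ of $\mu$.
\end{proposition}

This game has no duplicate actions. The proposition applies to the uniform
distribution on $\pm(1,1,1,1)$, to the uniform distribution on
$\pm(1,1,-1,-1)$, and to all their mixtures. Each of these is robust on its
own in the sense of \citet{mu26}. So there is no smallest robust set in that
sense, and no sufficiently close game has a unique BIBCE.

\subsection{Scope of the results}

The assumption of no duplicate actions cannot be dropped. In a complete
information game with constant payoffs, every action profile is robust on its
own.

The construction uses perturbed types whose best responses depend on the
behavior of others. The definitions of \citet{km} and \citet{mu26} allow such
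types. I do not know whether Theorem~\ref{thm:main} has an analogue for
canonical elaborations, in which every perturbed type has a dominant action.
The uniqueness obtained here is uniqueness of BNE, and I do not claim that the
games are dominance solvable. Finally, the proof gives no bound on the number
of types and no procedure for computing $\calM$ from the payoffs.

\appendix
\begin{center}\Large\bf Appendix\end{center}

\section{Proofs for Section~\ref{sec:robust}}\label{app:robust}

We use the fact that if discrete probability distributions converge pointwise
to a probability distribution, then they converge in total variation.

\subsection{Proof of Lemma~\ref{lem:limit}}

A subsequence of $(\mu^k)$ converges at every point of the countable set
$A\times T\times\Theta$. By (E2) and the finiteness of $A$, the limit $\mu$
has marginal $\pi$. So $\mu\in\calO$, and the convergence is in total
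variation. The same argument shows that $\calO$ is compact.

Fix $i,t_i,a_i,a_i'$. In the $k$-th equilibrium, the expectation of
$\theta_i(a)-\theta_i(a_i',a_{-i})$ is nonnegative on the event that player
$i$ has a standard type, has label $t_i$, and plays $a_i$. Replacing ``has a
standard type'' by ``has $\theta_i\in\Theta_i$'' adds an event of probability
at most $\varepsilon_k$. Since the functions in $\Theta_i$ are uniformly
bounded, $\mu$ is obedient.

Given $s_i$, the action of player $i$ is independent of $(s_{-i},\theta)$. So
(E3) gives
$|\mu^k(a_i,t,\theta)-\mu^k(a_i,t_i)\pi(t_{-i},\theta\mid t_i)|
\le2\varepsilon_k$, and $\mu$ is belief-invariant. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:finite}}

Let $U=(S,P)$. Take an increasing sequence of nonempty finite sets whose union
is the support of $P$. Let $P_m$ be $P$ conditioned on the $m$-th set, and let
$U_m$ be the resulting finite game. Then $P_m\to P$, and
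$P_m(\cdot\mid s_i)\to P(\cdot\mid s_i)$ for every type. Standard types remain
standard. For each player, finitely many types satisfying the bound in (E3)
have total probability above $1-\varepsilon-\gamma$. Hence $U_m$ is an
$(\varepsilon+\gamma)$-elaboration for large $m$.

Let $\sigma^m$ be any BNE of $U_m$. Every subsequence has a further
subsequence that converges, type by type, to some profile $\sigma$. Payoffs
are bounded, so the payoff vector of each type converges along it. Thus
$\sigma$ is a BNE of $U$, and the outcomes converge to that of $\sigma$. It
follows that, for large $m$, every BNE outcome of $U_m$ is within distance
$\gamma$ of a BNE outcome of $U$. The same argument with $U_m=U=G$ shows that
the set of BNE outcomes of $G$ is closed. \hfill$\square$

\section{Proofs for Section~\ref{sec:main}}\label{app:main}

\subsection{Circuits}

Let $\calX$ be a compact subset of a Euclidean space, each of whose
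coordinates belongs to one of the players. Fix a point $w^\dagger\in\calX$.

A \emph{gate} belongs to a player and chooses a probability of being
\emph{on} rather than \emph{off}. It has a real \emph{input}, and it
\emph{best responds} if it is on when the input is positive and off when the
input is negative. A \emph{circuit} is a finite sequence of gates. The input
of a gate of player $j$ is an affine function of the coordinates of
$w\in\calX$ and the on-probabilities of earlier gates, and it may involve only
coordinates and gates that belong to players other than $j$. An \emph{estimate
held by $j$} is an affine function of the coordinates and on-probabilities
that belong to $j$.

\begin{lemma}\label{lem:circuit}
For every continuous $\varphi:\calX\to\R$, every player $j$, and every
$\gamma>0$, there are a circuit and an estimate $\hat\varphi$ held by $j$ such
that the following hold whenever all gates best respond.
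\begin{enumerate}
\item[(a)] For every $w\in\calX$, $|\hat\varphi-\varphi(w)|<\gamma$.
\item[(b)] If $w=w^\dagger$, then no gate has input zero.
\end{enumerate}
\end{lemma}

Note that (b) determines, one gate after another, the behavior of the whole
circuit at $w^\dagger$.

\begin{proof}
Let $\mathcal F_j$ be the set of continuous functions for which the claim
holds for player $j$ and all $\gamma$. It is closed under uniform limits. It
is a linear space, because circuits can be placed side by side. It contains
the constants and the coordinates that belong to $j$.

We show that if $\varphi\in\mathcal F_j$, $j'\ne j$, and $g:\R\to\R$ is
continuous, then $g\circ\varphi\in\mathcal F_{j'}$. Take an estimate
$\hat\varphi$ with error less than $\gamma'\in(0,1)$. Take a partition
$c_0<\dots<c_N$ of $[\min\varphi-1,\max\varphi+1]$ with mesh less than
$\gamma'$, avoiding the value of $\hat\varphi$ at $w^\dagger$. For
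$m=1,\dots,N$, add a gate of player $j'$ with input $\hat\varphi-c_m$, and let
$z_m$ be its on-probability. If $c_m\le\hat\varphi<c_{m+1}$, the estimate
\[
g(c_0)+\sum_{m'=1}^N\big(g(c_{m'})-g(c_{m'-1})\big)z_{m'}
\]
equals $g(c_m)$, except that it lies between $g(c_{m-1})$ and $g(c_m)$ when
$\hat\varphi=c_m$. By uniform continuity, it satisfies (a) for
$g\circ\varphi$ when $\gamma'$ is small. The choice of the partition gives
(b).

Taking $g$ to be the identity shows that every $\mathcal F_j$ contains every
coordinate, and hence every linear function. Taking $g=\exp$ shows that it
contains the exponential of every linear function. By the Stone--Weierstrass
theorem, these exponentials span a dense subspace of the continuous functions
on $\calX$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:realize}}

We construct a finite game $U^\kappa$ for every positive integer $\kappa$, and
show that it has the required properties when $\kappa$ is large.

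\medskip\noindent\textbf{Step 1: A continuous system.}
For $\beta>0$, let $\Lambda_r^\beta$ be the set of $\rho\in\Lambda_r$ for
which one coordinate of $y_r^\circ+\zeta_r(\rho)$ exceeds all the others by at
least $\beta$. Ties have probability zero, so $\nu_r(\Lambda_r^\beta)\to1$ as
$\beta\to0$. Let $\tilde\nu_r$ be $\nu_r$ conditioned on $\Lambda_r^\beta$,
and define $\tilde b$ and $\tilde\Phi$ using $\tilde\nu_r$ in place of
$\nu_r$. Ties still have probability zero at every $y_r$, so $\tilde b$ is
continuous. Moreover, $\tilde b_r$ is constant where
$|y_r-y_r^\circ|<\beta/2$, and
$d(\tilde b_r(y_r),b_r(y_r))\le1-\nu_r(\Lambda_r^\beta)$ for all $y_r$. Fix
$\beta$ so small that
\begin{equation}\label{eq:beta}
d\big(\tilde b_r(y_r^\circ),b_r(y_r^\circ)\big)<\eta\ \text{ for all }r,
\qquad |\tilde\Phi-\Phi|\le\alpha\ \text{ on }Y^p.
\end{equation}

By Lemma~\ref{lem:deform}(ii), there are numbers $R_\ell\ge1$, with $R_\ell=1$
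for $\ell\in W$, such that $|\Psi_\ell-\tilde\Phi_\ell|\le3\alpha R_\ell$ on
$Y^p$. Let $\calX$ be the compact set of pairs $w=(x,q)$, where
$x\in\Sigma^p$ and $q_{\ell,r}\in[0,1]^{E_r}$ for every site $\ell$ and type
$r$. Define $\Gamma:\calX\to Y^p$ by
\[
\Gamma_{\ell,r}(x,q)=v_{\ell,r}(x)+R_\ell\,h_r(q_{\ell,r}),
\]
and define $f:Y^p\to\calX$ by $f(y)=(x,q)$, where
\[
x_\ell=\tilde b(y_\ell),\qquad
q_{\ell,r}=Q_r\Big(\big(\Psi_{\ell,r}(y)-\tilde\Phi_{\ell,r}(y)\big)/R_\ell\Big).
\]
Both maps are continuous, and $\Gamma\circ f=\Psi$ by \eqref{eq:Q}.

Put $F=f\circ\Gamma$ and $w^*=(x^*,q^*)=f(y^*)$, so that $\Gamma(w^*)=y^*$. If
$w=F(w)$, then $\Gamma(w)$ is a fixed point of $\Psi$. Hence $\Gamma(w)=y^*$
and $w=w^*$. Also, $f$ is constant near $y^*$. We conclude that \emph{$w^*$ is
the only fixed point of $F$, and $F=w^*$ near $w^*$.}

\medskip\noindent\textbf{Step 2: The types.}
For each $r$, choose points $\rho_r^1,\rho_r^2,\dots$ in $\Lambda_r^\beta$
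whose empirical distributions converge weakly to $\tilde\nu_r$. Almost every
independent sample has this property. The game $U^\kappa$ has four kinds of
types.
\begin{itemize}
\item There is a \emph{ring type} $(r,\ell,k)$ of player $i$ for each of his
types $r$ in $U$, each site $\ell$, and $k=1,\dots,\kappa$.
\item There is an \emph{output gate} $(r,\ell,e,m)$ of player $j(e)$ for each
$r$, each site $\ell$, each switch $e=(\theta_i,a_{-i},a_{-i}')\in E_r$, and
$m=1,\dots,\kappa$. Its action ``on'' is $a_{j(e)}$, and its action ``off'' is
$a'_{j(e)}$.
\item There are \emph{circuit gates}, specified below. For each of them, two
actions of its player are designated as on and off.
\item There is a \emph{committed type} for each player and each of his
actions.
\end{itemize}
Ring types inherit the label of $r$. The other labels are arbitrary.

A strategy profile determines a point $w=(x,q)\in\calX$. Here $x_{\ell,r}$ is
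the average over $k$ of the mixed actions of the ring types $(r,\ell,k)$, and
$q_{\ell,r,e}$ is the average over $m$ of the on-probabilities of the output
gates $(r,\ell,e,m)$. Each coordinate belongs to the player whose types are
averaged.

Choose thresholds $c_m\in((m-1)/\kappa,m/\kappa)$, for $m=1,\dots,\kappa$,
that differ from all coordinates of $q^*$. Choose
$\gamma_\kappa\in(0,1/\kappa)$ smaller than every distance between a threshold
and a coordinate of $q^*$. Define the \emph{target actions} as follows. Ring
type $(r,\ell,k)$ plays the best action for $y_r^\circ+\zeta_r(\rho_r^k)$, and
output gate $(r,\ell,e,m)$ is on if and only if $c_m<q^*_{\ell,r,e}$. Let
$w^\dagger=(x^\dagger,q^\dagger)$ be the resulting point of $\calX$.

For each $(r,\ell,e)$, apply Lemma~\ref{lem:circuit} to the coordinate
$F_{\ell,r,e}$ of $F$ that corresponds to $q_{\ell,r,e}$. Use the point
$w^\dagger$, the accuracy $\gamma_\kappa$, and a player other than $j(e)$. The
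gates so obtained are the circuit gates. The input of output gate
$(r,\ell,e,m)$ is defined to be $\hat F_{\ell,r,e}-c_m$. Thus the input of
every gate is an affine function of the mixed actions of types of other
players.

\medskip\noindent\textbf{Step 3: The prior and the payoffs.}
We list states, each consisting of a type profile and a payoff profile, and
give each a weight. The prior is obtained by normalizing the weights. In every
state, a committed type receives $1$ from its own action and $0$ from any
other. A gate receives $0$ unless stated otherwise.

\emph{Main states} have total weight one. Draw $(s,\theta)$ from $P$, draw the
players' sites $\ell_i$ on the ring of length $p$ as in
Section~\ref{sec:ring}, and draw independent uniform indices
$k_i\in\{1,\dots,\kappa\}$. Player $i$ has type $(s_i,\ell_i,k_i)$ and payoff
function $\theta_i$. The main states containing $(r,\ell,k)$ have total weight
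$\omega_r=P(r)/(p\kappa)$.

\emph{Shock states.} For each ring type $(r,\ell,k)$ and each
$(\theta_i,a_{-i})\in\Theta_r\times A_{-i}$, there is a state of weight
$\eta\,\omega_r\,\rho_r^k(\theta_i,a_{-i})$. In it, the ring type has payoff
function $\theta_i$, and the opponents are committed to $a_{-i}$.

\emph{Switch states.} For each ring type $(r,\ell,k)$, each
$e=(\theta_i,a_{-i},a_{-i}')\in E_r$, and each $m$, there is a state of weight
$\eta\,\omega_r/(\kappa|E_r|)$. It contains the ring type and the output gate
$(r,\ell,e,m)$. The remaining players are committed to their actions in
$a_{-i}$. If $\ell\in W$, the ring type has payoff function $\theta_i$. If
$\ell\notin W$, its vector of payoffs is $o_e+R_\ell u_e/2$ when player $j(e)$
plays ``on,'' and $o_e-R_\ell u_e/2$ otherwise.

\emph{Reading states.} Write the input of a gate as
$\lambda_0+\sum_{t'}\sum_{a'}\lambda_{t',a'}\,\sigma(a'\mid t')$, where $t'$
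ranges over some ring types and gates of other players. For each $t'$, there
is a state containing the gate, $t'$, and committed types of the remaining
players. In it, the gate receives $\lambda_{t',a'}$ if it is on and $t'$ plays
$a'$, and $0$ if it is not on. If $t'$ is a ring type of player $i$, it has a
payoff function from $\Theta_i^0$ in this state. One more state contains the
gate and committed types only. In it, the gate receives $\lambda_0$ if it is
on, $0$ if it is off, and $-1$ from any other action. All reading states have
the same positive weight, chosen so that their total weight is at most
$\eta\min_r\omega_r/\kappa$.

Up to a positive factor, the expected payoff of a gate is its input if it is
on, $0$ if it is off, and $-1$ otherwise. So in every BNE the gates use only
on and off and best respond in the sense of Lemma~\ref{lem:circuit}, and the
committed types play their own actions. Now sum over the states that contain
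the ring type $(r,\ell,k)$, and divide by $\omega_r$. Up to a positive factor,
its payoff vector in a BNE is
\begin{equation}\label{eq:payoff}
\Gamma_{\ell,r}(w)+\zeta_r(\rho_r^k)+\xi,\qquad\text{where }|\xi|\le C/\kappa.
\end{equation}
The main states contribute $v_{\ell,r}(x)$. The shock and switch states
together contribute $R_\ell h_r(q_{\ell,r})+\zeta_r(\rho_r^k)$. The reading
states contribute $\xi$.

\medskip\noindent\textbf{Step 4: Every equilibrium is close to $w^*$.}
For each $\kappa$, take any BNE of $U^\kappa$, with averages
$w^\kappa=(x^\kappa,q^\kappa)$. Suppose that $w^\kappa\to w=(x,q)$ along a
subsequence. We show that $w=F(w)$.

By Lemma~\ref{lem:circuit}(a), output gate $(r,\ell,e,m)$ is on if
$c_m<F_{\ell,r,e}(w^\kappa)-\gamma_\kappa$ and off if
$c_m>F_{\ell,r,e}(w^\kappa)+\gamma_\kappa$. Hence
$|q^\kappa_{\ell,r,e}-F_{\ell,r,e}(w^\kappa)|\le2/\kappa$, and in the limit
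$q_{\ell,r,e}=F_{\ell,r,e}(w)$.

Next fix $r$, $\ell$, an action $a_i$, and $\lambda>0$. Consider the open set
of $\rho$ for which the $a_i$-coordinate of
$\Gamma_{\ell,r}(w)+\zeta_r(\rho)$ exceeds all the others by more than
$\lambda$. By \eqref{eq:payoff}, for large $\kappa$ in the subsequence, every
ring type $(r,\ell,k)$ with $\rho_r^k$ in this set plays $a_i$. By weak
convergence, $x_{\ell,r}(a_i)$ is at least the $\tilde\nu_r$-probability of
the set. Letting $\lambda\to0$ gives
$x_{\ell,r}(a_i)\ge\tilde b_r(\Gamma_{\ell,r}(w))(a_i)$. Both sides sum to one
over $a_i$, so equality holds.

Thus $w=F(w)$, and $w=w^*$ by Step~1. Since $\calX$ is compact and the
equilibria were arbitrary, any given neighborhood of $w^*$ contains the
averages of all BNE of $U^\kappa$ once $\kappa$ is large.

\medskip\noindent\textbf{Step 5: The equilibrium is unique and strict.}
Take $\kappa$ so large that $C/\kappa<\beta/4$ and every BNE of $U^\kappa$
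satisfies $F(w)=w^*$ and $|\Gamma(w)-y^*|<\beta/4$. Consider any BNE. The
vector \eqref{eq:payoff} differs from $y_r^\circ+\zeta_r(\rho_r^k)$ by less
than $\beta/2$. Since $\rho_r^k\in\Lambda_r^\beta$, the target action is the
only best response of each ring type. Also
$|\hat F_{\ell,r,e}-q^*_{\ell,r,e}|<\gamma_\kappa$, so the target action is
the only best response of each output gate. Hence $w=w^\dagger$. By
Lemma~\ref{lem:circuit}(b), the actions of the circuit gates are then
determined, and each is the only best response. So $U^\kappa$ has at most one
BNE, and any BNE is strict. Being finite, it has one.

\medskip\noindent\textbf{Step 6: The game is close to $U$.}
The states that are not main states have total weight at most
$2n\eta+\eta\le3n\eta$, and so they have probability at most $3n\eta$. Given
any ring type, they have probability at most $3\eta$.

Conditional on the main states, $(\tau(s),\theta)$ has the same distribution
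as in $U$, and ring type $(r,\ell,k)$ has the same belief about the opponents'
labels and $\theta$ as type $r$. So (E2) and (E3) hold with
$\varepsilon+3n\eta$. If $r$ is standard and $\ell\in W$, then $(r,\ell,k)$ is
standard, because all its payoff functions lie in
$\Theta_r\subseteq\Theta_i$. Conditional on the main states, some player's
site is outside $W$ with probability at most $2nH/p\le n\eta$. So (E1) holds
with $\varepsilon+4n\eta$.

Finally, $x_\ell^\dagger\in\Sigma$ does not depend on $\ell$. Conditional on
the main states, the equilibrium outcome is therefore the outcome of
$x_0^\dagger$ in $U$. As $\kappa\to\infty$, we have
$x_0^\dagger\to x_0^*=\tilde b(y^\circ)$ by Steps~4 and~5. By
\eqref{eq:beta}, for large $\kappa$ the outcome of $x_0^\dagger$ is within
distance $n\eta$ of the outcome of $b(y^\circ)$. The remaining states add at
most $3n\eta$. \hfill$\square$

\section{Proofs for Section~\ref{sec:discussion}}

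\subsection{Proof of Proposition~\ref{prop:parity}}

Let $(S,P)$ be an $\varepsilon$-elaboration, and let $N$ be the event that
some player's type is not standard, so that $P(N)\le\varepsilon$. We mark
types in rounds. In round $0$, mark the nonstandard types. In each later
round, mark every unmarked type that assigns probability greater than $1/2$ to
the event that $N$ occurs or all three opponents were marked in earlier
rounds. Call a type \emph{free} if it is never marked. By monotone
convergence, a free type assigns probability at least $1/2$ to the event that
$N$ does not occur and some opponent is free.

Let $X$ be the expected number of players whose types are standard and marked.
Let $B$ be the event that all four types are standard and marked. Then
$4P(B)\le X$. At any type profile, at most one player is marked later than all
three of his opponents. Summing the marking condition over the standard marked
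types therefore gives
\[
X\le2\big(4P(N)+P(B)\big)\le8\varepsilon+X/2.
\]
So $X\le16\varepsilon$, and all four players are free with probability at
least $1-17\varepsilon$.

Suppose first that the free types randomize uniformly and independently. Let
the marked types play a BNE $\sigma$ of the game that remains. Now change the
recommendations at the \emph{good} profiles, which are those outside $N$ with
at least two free players. If all players are free, draw the action profile
from $\mu$. Otherwise, draw the actions of the marked players from $\sigma$,
and draw the actions of the free players uniformly among those that make the
product equal to one. The distribution of each player's recommendation is
unchanged, so the rule is belief-invariant.

Given either recommendation, a free type assigns probability at least $1/2$ to
the good profiles. Disobeying costs $2$ there and gains at most $2$ elsewhere.
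For a marked standard type, the only change is at good profiles, where
disobeying used to have no effect on its expected payoff and now costs $2$.
For a nonstandard type, nothing has changed. Hence the rule is a BIBCE, and
its outcome is within distance $17\varepsilon$ of $\mu$. \hfill$\square$

\begin{thebibliography}{99}\small

\bibitem[Carlsson and van Damme(1993)]{cvd}
Carlsson, H. and E. van Damme (1993). Global games and equilibrium selection.
\emph{Econometrica} 61, 989--1018.

\bibitem[Cybenko(1989)]{cybenko}
Cybenko, G. (1989). Approximation by superpositions of a sigmoidal function.
\emph{Mathematics of Control, Signals and Systems} 2, 303--314.

\bibitem[Daskalakis et~al.(2009)]{dgp}
Daskalakis, C., P. W. Goldberg, and C. H. Papadimitriou (2009). The complexity
of computing a Nash equilibrium. \emph{SIAM Journal on Computing} 39,
195--259.

\bibitem[Frankel et~al.(2003)]{fmp}
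Frankel, D. M., S. Morris, and A. Pauzner (2003). Equilibrium selection in
global games with strategic complementarities. \emph{Journal of Economic
Theory} 108, 1--44.

\bibitem[Govindan et~al.(2023)]{glp}
Govindan, S., R. Laraki, and L. Pahl (2023). On sustainable equilibria.
\emph{Journal of Economic Theory} 213; arXiv:2005.14094.

\bibitem[Govindan and Wilson(2005)]{gw}
Govindan, S. and R. Wilson (2005). Essential equilibria. \emph{Proceedings of
the National Academy of Sciences} 102, 15706--15711.

\bibitem[Harsanyi(1973)]{harsanyi}
Harsanyi, J. C. (1973). Games with randomly disturbed payoffs: A new rationale
for mixed-strategy equilibrium points. \emph{International Journal of Game
Theory} 2, 1--23.

\bibitem[Hirsch(1976)]{hirsch}
Hirsch, M. W. (1976). \emph{Differential Topology}. Springer.

\bibitem[Hoshino and Ui(2026)]{hu}
Hoshino, T. and T. Ui (2026). A unique potential maximizer need not be robust.
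arXiv:2612.40977.

\bibitem[Kajii and Morris(1997)]{km}
Kajii, A. and S. Morris (1997). The robustness of equilibria to incomplete
information. \emph{Econometrica} 65, 1283--1309.

\bibitem[Krasnosel'skii and Zabreiko(1984)]{kz}
Krasnosel'skii, M. A. and P. P. Zabreiko (1984). \emph{Geometrical Methods of
Nonlinear Analysis}. Springer.

\bibitem[Liu(2015)]{liu}
Liu, Q. (2015). Correlation and common priors in games with incomplete
information. \emph{Journal of Economic Theory} 157, 49--75.

\bibitem[Milgrom and Weber(1985)]{mw}
Milgrom, P. R. and R. J. Weber (1985). Distributional strategies for games
with incomplete information. \emph{Mathematics of Operations Research} 10,
619--632.

\bibitem[Morris et~al.(2024)]{mot}
Morris, S., D. Oyama, and S. Takahashi (2024). Implementation via information
design in binary-action supermodular games. \emph{Econometrica} 92, 775--813.

\bibitem[Morris and Ui(2005)]{mu05}
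Morris, S. and T. Ui (2005). Generalized potentials and robust sets of
equilibria. \emph{Journal of Economic Theory} 124, 45--78.

\bibitem[Morris and Ui(2026)]{mu26}
Morris, S. and T. Ui (2026). Incomplete information robustness.
arXiv:2502.19075, version of September 2026.

\bibitem[O'Neill(1953)]{oneill}
O'Neill, B. (1953). Essential sets and fixed points. \emph{American Journal of
Mathematics} 75, 497--509.

\bibitem[Oyama and Takahashi(2020)]{ot}
Oyama, D. and S. Takahashi (2020). Generalized belief operator and robustness
in binary-action supermodular games. \emph{Econometrica} 88, 693--726.

\bibitem[Pram(2019)]{pram}
Pram, K. (2019). On the equivalence of robustness to canonical and general
elaborations. \emph{Journal of Economic Theory} 180, 1--10.

\bibitem[Rubinstein(1989)]{rubinstein}
Rubinstein, A. (1989). The electronic mail game: Strategic behavior under
``almost common knowledge.'' \emph{American Economic Review} 79, 385--391.

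\bibitem[Takahashi(2020)]{takahashi}
Takahashi, S. (2020). Non-equivalence between all and canonical elaborations.
\emph{Japanese Economic Review} 71, 43--57.

\bibitem[Ui(2001)]{ui}
Ui, T. (2001). Robust equilibria of potential games. \emph{Econometrica} 69,
1373--1380.

\bibitem[Weinstein and Yildiz(2007)]{wy}
Weinstein, J. and M. Yildiz (2007). A structure theorem for rationalizability
with application to robust predictions of refinements. \emph{Econometrica} 75,
365--400.

\end{thebibliography}
\end{document}
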